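\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amscd,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\operatorname{wt}}


\begin{document}

\title{A short proof of the stable rank theorem for products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hanke showed that if $(\Z/p)^r$ acts freely on a product $X$ of spheres and $p>3\dim X$, then $r$ is at most the number of odd dimensional factors. We give a short, self-contained proof, which needs only $p>2\dim X$. It uses polynomial forms, the Gysin sequence and Krull's height theorem. The same argument gives a bound on $p$ that depends only on the number of factors.
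\end{abstract}

\maketitle

\section{Introduction}

One way to measure the symmetry of a space is to ask how large a group can act freely on it. For a prime $p$, the largest $r$ such that $(\Z/p)^r$ acts freely by homeomorphisms is called the \emph{free $p$-rank} of the space. For a single sphere its value goes back to Smith \cite{Sm}.

\begin{thm}
Let $p$ be odd. Then $S^n$ has free $p$-rank $1$ if $n$ is odd, and $0$ if $n$ is even.
\end{thm}

Now consider a product
\[
   X=S^{n_1}\times\dots\times S^{n_k}, \qquad k\geq 1,\quad n_j\geq 1,
\]
with $k_o$ odd dimensional and $k_e$ even dimensional factors. Rotating the odd dimensional ones gives a free action of $(\Z/p)^{k_o}$. For odd $p$ this is expected to be optimal.

\begin{conj}\label{conj}
A free action of $(\Z/p)^r$ on $X$ forces $r\leq k$, and $r\leq k_o$ if $p$ is odd.
\end{conj}

The cases in which $r\leq k$ is known include the following.
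\begin{enumerate}[1)]
\item There are at most two factors (Heller \cite{He}).
\item All $n_j$ are equal and $p$ is odd (Carlsson \cite{Carl} for homologically trivial actions, Adem and Browder \cite{AB} in general).
\item The action is cellular, and the $n_j$ are large in terms of $p$, $k$ and their differences (Okutan and Yal\c{c}\i n \cite{OY}).
\item $p=2$ (a recent preprint of VandeBogert \cite{V}).
\item $p>3\dim X$ (Hanke \cite[Theorem 1.3]{Han}, who obtains $r\leq k_o$).
\end{enumerate}

Our purpose is to give a short proof of Hanke's theorem. It yields a slightly stronger statement.

\begin{thm}\label{main}
Let $p>2\dim X$. If $(\Z/p)^r$ acts freely on $X$, then $r\leq k_o$.
\end{thm}

Changing the weights used in the proof removes the dependence on the dimensions. We have not found the resulting statement in the literature.

\begin{thm}\label{uniform}
For each $k$ there is a number $p_0(k)$ such that Conjecture \ref{conj} holds for all primes $p>p_0(k)$ and all products of $k$ spheres.
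\end{thm}

For actions of $(S^1)^r$, the bound $r\leq k_o$ is proved by counting generators and relations in a commutative rational model of the Borel space \cite{AH,Hal}. Over $\F_p$ there are in general no commutative models. The substitute used in \cite{Han} is the filtered algebra of polynomial forms of Cenkl and Porter \cite{CP}, which computes cohomology in filtration levels below $p$. Hanke builds a small model along a Postnikov tower of the Borel space. Most of the work lies in S\"orensen's tame Hirsch lemma for non-simply connected spaces, which controls each stage of the tower.

We keep the forms and the final count, and replace the construction of the model. First we induce the action from $G=(\Z/p)^r$ to the torus $T=(S^1)^r$. The resulting space $W=T\times_G X$ has a model that can be read off from its cohomology ring. Then we deform this model over $\F_p[t_1,\dots,t_r]$, by comparison with a Cartan complex for the $T$-action. In that complex the $t_a$ are formal variables of filtration level zero. Each step of the deformation therefore takes place in one filtration level, where it amounts to lifting a cocycle. Postnikov towers, the tame Hirsch lemma, localization, the cohomology of Eilenberg--MacLane spaces and the homotopy groups of spheres are not needed.

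Section \ref{proof} deduces Theorem \ref{main} from the existence of the model. This step is a shortened form of \cite[Section 2]{Han}, which rests on Halperin's pure models \cite{Hal}. Section \ref{forms} proves the version of the Cenkl--Porter theorem that we use, by an explicit contraction in the manner of Dupont \cite{Du}. Section \ref{gysin} adapts the classical Koszul and Cartan complexes of a principal bundle \cite{Cart} to filtered forms; see \cite{Fr} for a version with singular cochains. Section \ref{small} constructs the model. Its rational counterpart is the Grivel--Halperin--Thomas model of a fibration \cite[Theorem 2.5.1]{AP}. Theorem \ref{uniform} is proved in the appendix, which is not needed for Theorem \ref{main}.

The method gives no information at small odd primes.

\section{Proof of Theorem \ref{main}}\label{proof}

Let $G=(\Z/p)^r$ act freely on $X$, put $N=\dim X$, and assume $p>2N$. Number the spheres so that $n_j$ is even exactly for $j\leq k_e$. Algebras and cohomology are over $\F_p$ unless other coefficients are shown. We write $\Lambda$ for the free graded commutative algebra, and CDGA for commutative differential graded algebra. For a graded vector space $B$ we put
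\[
  B[t]=B\otimes\F_p[t_1,\dots,t_r],\qquad \deg t_a=2.
\]
The symbol $(t)$ stands for the ideal $(t_1,\dots,t_r)$, and similarly for other families of variables. Let
\[
  M=\Lambda(s_1,\dots,s_r,\ x_1,\dots,x_k,\ y_1,\dots,y_{k_e}),
\]
where $\deg s_a=1$, $\deg x_j=n_j$ and $\deg y_j=2n_j-1$. We shall prove the following in Section \ref{small}.

\begin{prop}\label{model}
There is a differential $D$ making $M[t]$ a CDGA, such that
\begin{enumerate}[1)]
\item $Dt_a=Ds_a=0$ for all $a$;
\item $Dy_j\equiv x_j^2$ modulo the ideal $(s,t)$, for $j\leq k_e$;
\item some power of each $t_a$ is a coboundary.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let
\[
  \pi\colon M[t]\longrightarrow P=\F_p[t_1,\dots,t_r,x_1,\dots,x_{k_e}]
\]
be the algebra map that sets all generators of odd degree to zero. Let $I\subset P$ be the ideal generated by the $k$ elements
\[
   \pi(Dy_j)\quad (j\leq k_e),\qquad \pi(Dx_j)\quad (j>k_e).
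\]
They are homogeneous of positive degree. Since $Ds_a=0$, we have $\pi(Dv)\in I$ for every generator $v$ of odd degree. Any monomial of odd degree has the form $vz$ with such a $v$, and $\pi(D(vz))=\pi(Dv)\pi(z)$. Hence $\pi$ maps all coboundaries of even degree into $I$.

By 3), the radical of $I$ contains each $t_a$. By 2), it then contains $x_1,\dots,x_{k_e}$. So it is the maximal ideal $(t_1,\dots,t_r,x_1,\dots,x_{k_e})$, which has height $r+k_e$. Krull's height theorem \cite[Theorem 10.2]{Ei} says that in a Noetherian ring a prime minimal over an ideal with $k$ generators has height at most $k$. Thus $r+k_e\leq k$, that is, $r\leq k_o$.
\end{proof}

\section{Singular cohomology via polynomial forms}\label{forms}

In this section $p$ may be any odd prime. A \emph{filtered CDGA} is a CDGA $B$ that is the union of subcomplexes $B_0\subset B_1\subset\cdots$ with $1\in B_0$ and $B_qB_{q'}\subset B_{q+q'}$. We put $B_q=0$ for $q<0$. A map is \emph{filtered} if it preserves each level.

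Let $\Omega=\F_p[u]\otimes\Lambda(du)$ be the algebra of polynomial forms on the interval, and let
\[
  \Omega_q=\{f+g\,du \mid f,g\in\F_p[u],\ \deg f\leq q,\ \deg g<q\}.
\]
We regard $\Omega^{\otimes n}$ as the forms on the cube $[0,1]^n$. To restrict a form to a face, evaluate one tensor factor at $u=0$ or $u=1$, with $du=0$. To pull it back along a projection forgetting one coordinate, insert a tensor factor $1$.

For a space $Y$, let $A_q(Y)$ consist of the families of forms $\omega_\sigma\in\Omega_q^{\otimes n}$, indexed by all singular cubes $\sigma\colon[0,1]^n\to Y$, that are compatible with these two operations. Then $A(Y)=\bigcup_qA_q(Y)$ is a filtered CDGA, contravariant in $Y$. For $Y'\subset Y$, let $A_q(Y,Y')$ be the kernel of $A_q(Y)\to A_q(Y')$.

The two lowest levels are familiar. If $Y$ is path connected, then $A_0(Y)=\F_p$. Next, the basis $1-u,\ u,\ du$ of $\Omega_1$ is dual to the cells of $[0,1]$, so $\Omega_1^{\otimes n}$ is the cellular cochain complex of the cube. A family in $A_1(Y)$ is thus determined by the coefficients of $du\otimes\dots\otimes du$ in the $\omega_\sigma$, and these can be any function of $\sigma$ that vanishes on degenerate cubes. So $A_1(Y,Y')$ is the normalized cubical singular cochain complex, with cohomology $H^*(Y,Y')$.

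\begin{lem}\label{derham}
There is a natural cochain retraction $\rho\colon A_{p-1}(Y,Y')\to A_1(Y,Y')$ with the following properties, where $[\alpha]\in H^*(Y,Y')$ denotes the class of $\rho\alpha$ for a cocycle $\alpha$.
\begin{enumerate}[1)]
\item For $1\leq q<p$, the map $\alpha\mapsto[\alpha]$ is an isomorphism $H^*(A_q(Y,Y'))\to H^*(Y,Y')$.
\item If $\alpha\in A_q(Y)$ and $\beta\in A_{q'}(Y,Y')$ are cocycles and $q+q'<p$, then $[\alpha\beta]=[\alpha]\cup[\beta]$.
\end{enumerate}
\end{lem}

\begin{proof}
A polynomial $g$ of degree less than $p-1$ can be integrated formally over $\F_p$. On $\Omega_{p-1}$ we may therefore define
\begin{align*}
  \rho(f+g\,du)&=f(0)(1-u)+f(1)u+\Big(\int_0^1g\Big)du,\\
  h(f+g\,du)&=\int_0^ug-u\int_0^1g.
\end{align*}
Then $\rho$ is a cochain retraction onto $\Omega_1$, both maps preserve each $\Omega_q$, and $dh+hd=\id-\rho$. On the $n$-cube use
\[
  \rho^{\otimes n}\qquad\text{and}\qquad
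  \sum_{i=1}^n\rho^{\otimes(i-1)}\otimes h\otimes\id^{\otimes(n-i)}.
\]
These operators commute with restriction to faces, because $\rho$ preserves values at the endpoints and the image of $h$ vanishes there. They commute with the projections, because $\rho(1)=1$ and $h(1)=0$. So they define natural operators $\rho$ and $h$ on $A_{p-1}(Y,Y')$ that preserve each level and satisfy $dh+hd=\id-\rho$. This proves 1).

In 2) we have $\alpha=\rho\alpha+dh\alpha$ and $\beta=\rho\beta+dh\beta$. Hence $\alpha\beta-\rho(\alpha)\rho(\beta)$ is a coboundary in $A_{q+q'}(Y,Y')$, and it suffices to treat $\alpha$ and $\beta$ of level $1$. The value of the cochain $\rho(\alpha\beta)$ on a cube is then a universal bilinear expression in the values of $\alpha$ and $\beta$ on its faces. So this pairing is dual to a natural chain map $C_*(Y)\to C_*(Y)\otimes C_*(Y)$ of normalized cubical chains, which sends a point $y$ to $y\otimes y$. By acyclic models \cite{EM}, any two such diagonal approximations are naturally homotopic. Hence the pairing induces the cup product.
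\end{proof}

\section{Filtered Gysin lemma}\label{gysin}

In this section we use only that $p>k+1$, which follows from $p>2N$. Regard $G$ as the $p$-torsion subgroup of $T=(S^1)^r$, and put
\[
   Z=X/G,\qquad W=(T\times X)/G.
\]
Then $W\to T/G$ is a bundle with fibre $X$, and $W\to Z$ is a principal $T$-bundle. The first projection determines the cohomology of $W$, and the second gives a cochain algebra for it. A monomial is \emph{square-free} if it is a product of distinct variables, taken in a fixed order.

\begin{lem}\label{cohom}
There are classes $\bar s_1,\dots,\bar s_r\in H^1(W)$, pulled back from $Z$, and classes $\bar x_j\in H^{n_j}(W)$, $1\leq j\leq k$, whose square-free monomials form a basis of $H^*(W)$. Each $\bar x_j^2$ is a linear combination of basis monomials that contain some $\bar s_a$.
\end{lem}

\begin{proof}
A rational matrix of order $p$ has size at least $p-1>k$. So $G$ acts trivially on the $k$-dimensional space of indecomposables of $H^*(X;\Q)$. Averaging gives invariant algebra generators. Hence $G$ acts trivially on $H^*(X;\Q)$, and on its subring $H^*(X;\Z)$.

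The $E_2$-term of the integral Serre spectral sequence of $W\to T/G$ is therefore free abelian of rank $2^{r+k}$. This is also the dimension of $H^*(W;\Q)=H^*(T\times X;\Q)^G$. A first nonzero differential would lower the rank, so all differentials vanish. Thus $H^*(W)\to H^*(X)$ is onto, first integrally and then mod $p$. Let the $\bar x_j$ be lifts of the standard generators of $H^*(X)$.

The covering $T\to T/G$ is classified by an element of $H^1(T/G;G)=H^1(T/G)^r$, whose components form a basis of $H^1(T/G)$. Let the $\bar s_a$ be their pullbacks to $W$. They classify the covering $T\times X\to W$. This covering is also pulled back from $X\to Z$, so the $\bar s_a$ come from $Z$. The Leray--Hirsch theorem gives the basis, and the last assertion holds because $\bar x_j^2$ restricts to zero on $X$.
\end{proof}

The $T$-bundle $W\to Z$ is the fibre product of $r$ circle bundles. Choose cocycles $c_1,\dots,c_r\in A_1(Z)$ representing their Euler classes mod $p$. Define a filtered CDGA by
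\[
  K=A(Z)\otimes\Lambda(\theta_1,\dots,\theta_r),\qquad
  \deg\theta_a=1,\qquad d\theta_a=c_a,\qquad
  K_q=\bigoplus_{J}A_{q-|J|}(Z)\,\theta_J.
\]
Here $J$ runs over the subsets of $\{1,\dots,r\}$, and $\theta_J=\prod_{a\in J}\theta_a$. A cochain map is an \emph{$m$-equivalence} if it is bijective on $H^i$ for $i\leq m$ and injective on $H^{m+1}$.

\begin{lem}[Filtered Gysin lemma]\label{koszul}
The pullback $A(Z)\to A(W)$ extends to a filtered CGDA map $\kappa\colon K\to A(W)$ with the following property. For $0\leq q<p$, the map $K_q\to A_{p-1}(W)$ is a $q$-equivalence, and it is a quasi-isomorphism if $q>r$.
\end{lem}

\begin{proof}
We prove this for all principal torus bundles over $Z$, by induction on $r$. For $q=0$ the assertion holds because $K_0=\F_p$ and $W$ is path connected. For $r=0$ and $q\geq1$ it is Lemma \ref{derham}.

Let $r,q\geq1$. Let $W'$ be the quotient of $W$ by the last circle factor, and let $\kappa'\colon K'\to A(W')$ be given by induction. Write $c=c_r$ and $\theta=\theta_r$. Let $E\to W'$ be the disc bundle with boundary $W$, and let $\mu\in A_1(E,W)$ represent its Thom class. We use $\kappa'$ and the projection to regard elements of $K'$ as forms on $E$. Both $c$ and $\mu$ represent the Euler class in $H^2(E)$, so $c-\mu=d\vartheta$ for some $\vartheta\in A_1(E)$. Extend $\kappa'$ by $\kappa(\theta)=\vartheta|_W$.

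Since $K_q=K'_q\oplus\theta K'_{q-1}$, we obtain the exact upper row of the diagram
\[
\minCDarrowwidth16pt
\begin{CD}
H^{i-2}(K'_{q-1}) @>c>> H^i(K'_q) @>>> H^i(K_q) @>>> H^{i-1}(K'_{q-1}) @>c>> H^{i+1}(K'_q)\\
@VVV @VVV @VVV @VVV @VVV\\
H^{i-2}(W') @>[c]>> H^i(W') @>>> H^i(W) @>>> H^{i-1}(W') @>[c]>> H^{i+1}(W').
\end{CD}
\]
The lower row is the Gysin sequence. The first, second and fourth squares commute by Lemma \ref{derham}. For the third, take a cocycle $\alpha+\theta\beta\in K_q$, so that $d\beta=0$ and $d\alpha+c\beta=0$. Its image on $W$ extends over $E$ as $\alpha+\vartheta\beta$, and
\[
   d(\alpha+\vartheta\beta)=d\alpha+(c-\mu)\beta=-\mu\beta.
\]
By Lemma \ref{derham}, the connecting map $H^i(W)\to H^{i+1}(E,W)$ takes its class to $-[\mu]\cup[\beta]$. This corresponds to $-[\beta]$ under the Thom isomorphism, so the third square commutes up to sign.

By induction and the five lemma, the middle vertical map is bijective for $i\leq q$ and injective for $i=q+1$. If $q>r$, the other four vertical maps are bijective for all $i$, and hence so is the middle one.
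\end{proof}

The \emph{Cartan complex} is the CDGA $K[t]$ with the differential
\[
   D|_{A(Z)}=d,\qquad Dt_a=0,\qquad D\theta_a=c_a-t_a.
\]
Modulo $(t)$ this is the differential of $K$. Each $K_q[t]$ is a subcomplex of $\F_p[t]$-modules.

\begin{lem}\label{nilp}
If $2m>N$, then $t_a^m$ is a coboundary in $K_2[t]$.
\end{lem}

\begin{proof}
For a cocycle $\alpha\in A_1(Z)$ we have $D(\theta_a\alpha)=c_a\alpha-t_a\alpha$. By Lemma \ref{derham}, $c_a\alpha$ is cohomologous in $A_2(Z)$ to a cocycle of $A_1(Z)$. So the same holds for $t_a\alpha$ in $K_2[t]$. Starting from $\alpha=1$ and repeating, we find that $t_a^m$ is cohomologous to a cocycle of degree $2m$ in $A_1(Z)$. But $H^{2m}(Z)=0$, because $Z$ is a closed $N$-manifold.
\end{proof}

\section{Small cochain models for actions on products of spheres}\label{small}

We begin by making $M$ a model of $W$. For $j\leq k_e$, Lemma \ref{cohom} gives $\bar x_j^2=b_j(\bar s,\bar x)$, where $b_j\in M$ is a linear combination of square-free monomials of degree $2n_j$ in the $s_a$ and $x_i$, each containing some $s_a$. Put
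\[
   ds_a=dx_j=0,\qquad dy_j=x_j^2-b_j.
\]
Give the generators the \emph{weights}
\[
   \wt(s_a)=1,\qquad \wt(x_j)=n_j,\qquad \wt(y_j)=2n_j,
\]
which are all less than $p$. Extend $\wt$ additively to monomials. Then $d$ preserves weights, and the spans $M_q$ of the monomials of weight at most $q$ make $M$ a filtered CDGA. From now on, square-free monomials are those in the $s_a$ and $x_j$.

\begin{lem}\label{fibre}
There is a filtered CDGA map $\phi\colon M\to K$ with $\phi(s_a)\in A_1(Z)$ such that $M_q\to K_q$ is a $q$-equivalence for $1\leq q<p$.
\end{lem}

\begin{proof}
The square-free monomials represent a basis of $H^*(M)$. Indeed, their classes are independent, because $s_a\mapsto\bar s_a$, $x_j\mapsto\bar x_j$, $y_j\mapsto0$ defines a cochain map $M\to H^*(W)$ that takes them to a basis. To see that they span, filter $M$ by the powers of the ideal $(s)$. The associated graded complex has differential $dy_j=x_j^2$, and its cohomology has dimension $2^{r+k}$ by the K\"unneth formula. So $\dim H^*(M)\leq2^{r+k}$, as required. Since $d$ preserves weights, the square-free monomials of weight at most $q$ represent a basis of $H^*(M_q)$.

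By Lemmas \ref{cohom} and \ref{koszul}, we can choose cocycles $\phi(s_a)\in A_1(Z)$ and $\phi(x_j)\in K_{\wt(x_j)}$ whose images under $\kappa$ represent $\bar s_a$ and $\bar x_j$. By Lemma \ref{derham}, the cocycle $\phi(x_j^2-b_j)\in K_{\wt(y_j)}$ maps to zero in $H^{2n_j}(W)$. By Lemma \ref{koszul}, it is the coboundary of an element of $K_{\wt(y_j)}$, which we take as $\phi(y_j)$.

By Lemma \ref{derham} again, the composite
\[
   H^*(M_q)\longrightarrow H^*(K_q)\longrightarrow H^*(W)
\]
sends each basis monomial to the corresponding basis monomial of $H^*(W)$. So it is injective, and bijective in degrees at most $q$. The second map is bijective in these degrees, and the lemma follows.
\end{proof}

We shall need only the following two cases, which hold because $\wt(v)\geq\deg v$ and $p-1\geq N+1$:
\begin{equation}\tag{$*$}
\begin{aligned}
  &M_{\wt(v)}\to K_{\wt(v)}\ \text{ is a $(\deg v-1)$-equivalence for each generator $v$},\\
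  &M_{p-1}\to K_{p-1}\ \text{ is an $(N+1)$-equivalence}.
\end{aligned}
\end{equation}

To deform $M$ we use an elementary lifting property.

\begin{lem}\label{lift}
Let $C$ be a cochain complex, bounded below, with $H^i(C)=0$ for $i<n$. Equip $C[t]$ with any $\F_p[t]$-linear differential that reduces modulo $(t)$ to that of $C$. Then $H^i(C[t])=0$ for $i<n$, and every cocycle of degree $n$ in $C$ lifts to a cocycle in $C[t]$.
\end{lem}

\begin{proof}
The filtration by the subcomplexes $(t)^jC[t]$ is finite in each degree. Its $j$-th quotient is a sum of copies of $C$ with degrees raised by $2j$, and has no cohomology below degree $n+2j$. This gives the first assertion. It also gives $H^{n+1}((t)C[t])=0$, and the obstruction to lifting a cocycle lies in this group.
\end{proof}

We apply this to mapping cones. The cone of a cochain map $f\colon B\to B'$ is $B^{i+1}\oplus B'^{\,i}$ in degree $i$, with differential $(z,\omega)\mapsto(-dz,\,d\omega-fz)$. The map $f$ is an $m$-equivalence if and only if its cone has no cohomology in degrees at most $m$.

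\begin{proof}[Proof of Proposition \ref{model}]
We construct an $\F_p[t]$-linear differential $D$ on $M[t]$ and an $\F_p[t]$-linear CDGA map
\[
   \Phi\colon (M[t],D)\longrightarrow (K[t],D),
\]
which reduce modulo $(t)$ to $d$ and $\phi$, and satisfy $D(M_q[t])\subset M_q[t]$ and $\Phi(M_q[t])\subset K_q[t]$ for all $q$.

Start with $Ds_a=0$ and $\Phi(s_a)=\phi(s_a)$. This is possible because $\phi(s_a)$ lies in $A(Z)$, and so is a cocycle in the Cartan complex. Take the other generators in order of increasing degree, with the $x_j$ before the $y_j$ in each degree. Let $v$ be the next one, of degree $n$ and weight $q$. Let $L\subset M$ be the subalgebra on the earlier generators, and suppose that $D$ and $\Phi$ have been defined on $L[t]$. By the choice of order, $L$ is closed under $d$, and $dv$ lies in $L_q=L\cap M_q$.

The complexes $L_q$ and $M_q$ agree in degrees below $n$, so the inclusion is an $(n-1)$-equivalence. By $(*)$, the cone $C$ of $\phi\colon L_q\to K_q$ then has no cohomology in degrees below $n$. The cone of $\Phi\colon L_q[t]\to K_q[t]$ is $C[t]$, with a differential as in Lemma \ref{lift}. Hence the cocycle $(dv,\phi v)\in C^n$ lifts to a cocycle $(z,\omega)$. This means that
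\[
   z\in L_q[t],\qquad \omega\in K_q[t],\qquad Dz=0,\qquad D\omega=\Phi z.
\]
Setting $Dv=z$ and $\Phi v=\omega$ completes the inductive step.

Properties 1) and 2) hold by construction, since $b_j\in(s)$. By $(*)$ and Lemma \ref{lift}, applied once more to the cone, $\Phi\colon M_{p-1}[t]\to K_{p-1}[t]$ is an $(N+1)$-equivalence. Choose $m$ with $2m\in\{N+1,N+2\}$. Then this map is injective on $H^{2m}$, and $\Phi(t_a^m)=t_a^m$ is a coboundary by Lemma \ref{nilp}. So $t_a^m$ is a coboundary in $M[t]$, which is property 3).
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix: Proof of Theorem \ref{uniform}}

Fix $k$. By passing to a subgroup, it suffices to exclude free actions with $r=k_o+1$, so that $r\leq k+1$. We repeat the argument with weights that are bounded in terms of $k$.

Let $\mathcal M$ be the finite set of formal monomials in $s_1,\dots,s_r,x_1,\dots,x_k$ with all exponents at most $2$. The dimensions $(n_1,\dots,n_k)$, together with $\deg s_a=1$, define a preorder on $\mathcal M$ by comparison of degrees. Only finitely many pairs consisting of $r$ and such a preorder occur. For each pair fix, once and for all, a tuple $(n'_1,\dots,n'_k)$ of positive integers that induces the preorder. For any $X$ giving rise to this pair, put
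\[
  \wt(s_a)=r+1,\qquad \wt(x_j)=(r+1)n'_j,\qquad \wt(y_j)=2\wt(x_j).
\]
Then for $z,z'\in\mathcal M$ we have
\[
   \deg z\leq\deg z'\iff\wt(z)\leq\wt(z').
\]
Let $p_0(k)\geq k+1$ be an upper bound for the weights of the elements of $\mathcal M$ in all these finitely many cases, and let $p>p_0(k)$.

Sections \ref{forms} and \ref{gysin} apply, since $p>k+1$. The differential of $M$ still preserves weights, because the monomials of $b_j$ have the same degree, and hence the same weight, as $x_j^2$. The weights of all generators lie in the range $r<q<p$. In this range Lemma \ref{koszul} gives $H^*(K_q)\cong H^*(W)$ in all degrees. The proof of Lemma \ref{fibre} therefore again constructs a filtered map $\phi$ with $\phi(s_a)\in A_1(Z)$. It also identifies $H^*(M_q)\to H^*(K_q)$, for $r<q<p$, with the inclusion into $H^*(W)$ of the span of the square-free monomials of weight at most $q$.

For $q=p-1$ this span is all of $H^*(W)$. For $q=\wt(v)$, with $v$ a generator, it contains every square-free monomial of degree less than $\deg v$. To see this, compare the monomial with $v$ if $v$ is $s_a$ or $x_j$, and with $x_j^2$ if $v=y_j$. Thus $(*)$ holds. The proof of Proposition \ref{model} and the argument of Section \ref{proof} now apply unchanged and give $r\leq k_o$, a contradiction. \qed

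\end{document}
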